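\documentclass{amsart}
\usepackage{amssymb,amsfonts,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ot}{\otimes}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Vect}{Vec}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\YD}{YD}

\begin{document}

\title[Liftings of basic quasi-Hopf algebras]{Liftings of basic quasi-Hopf
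algebras over abelian groups and groups of odd order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

A finite dimensional quasi-Hopf algebra $A$ over $\C$ is called basic if its
irreducible representations are one-dimensional. They then form a group $G$,
and the categories $\Rep A$ are exactly the pointed finite tensor categories.
Such algebras are classified in two steps: one finds the radically graded
ones, and then their liftings. Etingof and Gelaki \cite{eg} did this for $G$
of prime order, and Angiono \cite{a1} for cyclic $G$ of order prime to $210$.
The first step has since been completed for all abelian groups by Huang, Liu,
Yang and Ye \cite{hlyy}; see also \cite{ag}. For Hopf algebras the second step
is known as well. It is due to Angiono and Garc\'ia Iglesias \cite{agi} for
abelian $G$, and to Andruskiewitsch, Heckenberger and Vendramin \cite{ahv} for
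$G$ of odd order. For quasi-Hopf algebras it has, to our knowledge, remained
open even for general cyclic groups.

We complete the classification for all abelian groups and all groups of odd
order. Let $V$ be an object of the center $\cZ(\Vect_G^\omega)$ whose Nichols
algebra $\cB(V)$ is finite dimensional. The $\cB(V)$-modules in
$\Vect_G^\omega$ form a pointed finite tensor category $\cC(G,\omega,V)$. An
object of a braided fusion category will be said to be \emph{of diagonal type}
if the fusion subcategory it generates has a braided tensor functor to a
pointed braided fusion category.

\begin{theorem}\label{main}
Let $\cC$ be a pointed finite tensor category with group $G$. Assume that one
of the following holds:
\begin{enumerate}
\item[(a)] $G$ is abelian;
\item[(b)] $G$ has odd order;
\item[(c)] the elements $g\in G$ with $\Ext^1(\one,g)\ne0$ commute with each
other.
\end{enumerate}
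Then $\cC$ is tensor equivalent to some $\cC(G,\omega,V)$ with $V$ of diagonal
type. Two such categories are equivalent if and only if some tensor
equivalence $\Vect_G^\omega\to\Vect_{G'}^{\omega'}$ carries $V$ to $V'$.

In particular, a basic quasi-Hopf algebra $A$ whose group is abelian, or whose
dimension is odd, is twist equivalent to $\gr A$.
\end{theorem}

The possible $V$ are read off from Heckenberger's list \cite{h2}. Here are
three consequences. First, each dimension contains only finitely many
categories as in the theorem, since $G$, $\omega$ and $V$ then range over
finite sets. Second, the gradedness hypothesis in the main theorem of
\cite{ag} holds automatically. So if $G$ is abelian and $\cZ(\Vect_G^\omega)$
is pointed, for example if $G$ is any cyclic group, then $\cC$ is a
de-equivariantization of the comodule category of a pointed Hopf algebra.
Third, pointed finite tensor categories of odd dimension are tensor generated
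by objects of length $2$. This is conjectured in \cite{egno} for all
dimensions and proved in \cite{hlyy} for abelian groups.

One would like to have $\cC\cong\cC(G,\omega,V)$ for every finite group, with
$V$ not necessarily of diagonal type. We do not prove this. It would imply the
Andruskiewitsch--Schneider conjecture that finite dimensional pointed Hopf
algebras are generated in degree one.

Section 2 collects the results we use. Section 3 turns the lifting problem
into a deformation problem inside a braided fusion category. In \cite{eg} and
\cite{aam} the associator of a lifting is removed using the vanishing of a
third Hochschild cohomology group of the Nichols algebra. We use instead the
third cohomology $H^3(\cB(V))$ of the whole bialgebra complex. Its advantage
is that it is invariant under the Weyl groupoid. In Section 4 this invariance
gives the following result, without case by case computation.

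\begin{theorem}\label{main1}
Let $V$ be an object of diagonal type in a braided fusion category, and let
$\cB(V)$ be finite. Then $H^3(\cB(V))=0$.
\end{theorem}

This applies beyond pointed categories. Suppose that the semisimple objects of
a finite tensor category $\cC$ form a tensor subcategory $\cC_0$ (the
Chevalley property). If $P$ is the projective cover of $\one$, then
$V_\cC:=\rad P/\rad^2P$ is naturally an object of $\cZ(\cC_0)$; see Section 3.

\begin{theorem}\label{main2}
If $\cC$ has the Chevalley property and $V_\cC$ is of diagonal type, then
$\cC$ is tensor equivalent to the category of $\cB(V_\cC)$-modules in $\cC_0$.
\end{theorem}

Groups of odd order are treated in Section 5, where we extend a theorem of
\cite{ahv} from $\omega=1$ to all $\omega$.

\begin{theorem}\label{main3}
Let $G$ have odd order, and let $V\in\cZ(\Vect_G^\omega)$ have a finite
dimensional Nichols algebra. Then the elements of the support of $V$ commute
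with each other.
\end{theorem}

Theorems \ref{main} and \ref{main2} are deduced from Theorems \ref{main1} and
\ref{main3} in Subsection \ref{deduce}.

\section{Preliminaries}

The ground field is $\C$, except in parts of Subsection \ref{refl} and Section
5. We follow \cite{egno} for tensor categories, \cite{d} for quasi-bialgebras
and \cite{hs} for Nichols algebras. Associativity constraints are suppressed.

\subsection{Nichols algebras}

A pre-Nichols algebra of $V$ is a graded Hopf algebra $R$ in a braided
category which has $R[0]=\one$ and is generated by $R[1]=V$. It maps onto
$\cB(V)$. We call $R$ finite if it has finite length. The support of
$V\in\cZ(\Vect_G^\omega)$ is the set of $g$ with $V_g\ne0$.

\begin{theorem}[{\cite[Theorems 0.1 and 0.2]{hlyy}}]\label{hlyy}
Let $N$ be a finite abelian group.
\begin{enumerate}
\item[(i)] If the support of $V\in\cZ(\Vect_N^\omega)$ generates $N$ and
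$\cB(V)$ is finite, then $V$ is a direct sum of invertible objects.
\item[(ii)] Every finite pre-Nichols algebra in $\cZ(\Vect_N^\omega)$ is a
Nichols algebra.
\end{enumerate}
\end{theorem}

Part (ii) is stated there in dual form; for $\omega=1$ it is Angiono's theorem
\cite{a2}. The next result was proved by Angiono, Kochetov and Mastnak, using
the defining relations found in \cite{a2}.

\begin{theorem}[\cite{akm}]\label{akm}
Let $V$ be a Yetter--Drinfeld module over a finite abelian group, with
$\dim\cB(V)<\infty$. Then there is no nonzero morphism of Yetter--Drinfeld
modules from the space $\Tor_2^{\cB(V)}(\C,\C)$ of minimal relations to $V$.
\end{theorem}

\subsection{Reflections}\label{refl}

Let $\cD$ be $\cZ(\Vect_G^\omega)$, or the category $\cD_\chi$ of finite
dimensional $\Z^\theta$-graded spaces over any field, braided by a bicharacter
$\chi$. Let $M=(M_1,\dots,M_\theta)$ be simple objects such that
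$\cB(M):=\cB(\bigoplus M_j)$ is finite. For $j\ne i$ let $m_{ij}$ be the
largest $m$ with $(\ad M_i)^m(M_j)\ne0$. Define $R_iM$ by
$$
(R_iM)_i=M_i^*,\qquad (R_iM)_j=(\ad M_i)^{m_{ij}}(M_j).
$$
These objects are simple, $R_iR_iM\cong M$, and $R_i$ does not change the
numbers $m_{ij}$, $j\ne i$. If $\cB(M)=K\#\cB(M_i)$, then
$$
\cB(R_iM)\cong\Omega(K)\#\cB(M_i^*).
$$
Here $\Omega$ is an equivalence between the Yetter--Drinfeld categories of
$\cB(M_i)$ and $\cB(M_i^*)$ which does not change underlying objects. These
results are due to \cite{h1,ahs,hs} in the untwisted case; see \cite{li} for
arbitrary abelian rigid braided categories. By \cite{bls} there is also an
equivalence
\begin{equation}\label{ydeq}
\YD(\cB(M))\cong\YD(\cB(R_iM))
\end{equation}
of the categories of Yetter--Drinfeld modules in $\cD$, which again does not
change underlying objects.

Give $M_j$ the degree $\alpha_j$, where $\Pi=(\alpha_1,\dots,\alpha_\theta)$
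is a basis of $\Z^\theta$. The degrees of $R_iM$ form the new basis
$-\alpha_i$, $\alpha_j+m_{ij}\alpha_i$ ($j\ne i$). By a reflection of $M$ or
$\Pi$ we mean the result of any sequence of the $R_i$. The following facts are
well known (for (ii) cf.\ \cite{ch}); we include short proofs.

\begin{lemma}\label{weyl}
{\rm (i)} Up to order, $-\Pi$ is a reflection of $\Pi$.

{\rm (ii)} If $\theta=2$, then $m_{12}m_{21}\le3$ for some reflection of $M$.
\end{lemma}

\begin{proof}
Finite Nichols algebras have palindromic Hilbert polynomials $h_M(t)$. So
$h_{R_iM}=t^{-n_i\alpha_i}h_M$, where $n_i>0$ is the top degree of $\cB(M_i)$.
Hence a reflection $M'$, with basis $(\beta_i)$, has $h_{M'}=t^{-\gamma}h_M$
for some degree $\gamma$ of $\cB(M)$, and $R_i$ replaces $\gamma$ by
$\gamma+n_i\beta_i$. In particular only finitely many vectors occur in the
reflections of $\Pi$.

(i) Call the sum of the coordinates in $\Pi$ the height, and choose $M'$ with
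$\gamma$ of maximal height. Then no $\beta_i$ has positive height, so $\gamma$
is the top degree of $\cB(M)$. Thus $h_{M'}(t)=h_M(t^{-1})$. The bases
$(\beta_i)$ and $-\Pi$ therefore span the same cone, and so they coincide up
to order.

(ii) Alternating $R_1$ and $R_2$ gives bases $\{-\beta_r,\beta_{r+1}\}$,
$r\in\Z$, with $\beta_{r-1}+\beta_{r+1}=c_r\beta_r$. Here $c_r,c_{r+1}$ are
the numbers $m_{12},m_{21}$ of the corresponding reflection, in some order.
Suppose that always $c_rc_{r+1}\ge4$. Delete every $\beta_r$ with $c_r=1$.
Each deletion lowers the two neighboring coefficients, which were at least
$4$, by one. The remaining sequence satisfies a recurrence of the same form
with all coefficients at least $2$. So it is unbounded, a contradiction.
\end{proof}

In $\cD_\chi$ put $Q(\mu)=\chi(\mu,\mu)$ and
$b(\mu,\nu)=\chi(\mu,\nu)\chi(\nu,\mu)$. Let $M_j$ be the line of degree
$\alpha_j$, spanned by $x_j$, and let $q=Q(\alpha_i)$. Then (see \cite{hs})
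\begin{equation}\label{mij}
m_{ij}=\min\{m\ge0:\ (1+q+\dots+q^m)(1-q^mb(\alpha_i,\alpha_j))=0\}.
\end{equation}
Over $\C$ we have $\cB(M_i)=\C[x_i]/(x_i^N)$, where $N\ge2$ is the order of
$q$. The part of $\cB(M_i\oplus M_j)$ of degree one in $x_j$ has the basis
\begin{equation}\label{basis}
(\ad x_i)^s(x_j)\,x_i^t,\qquad 0\le s\le m_{ij},\quad 0\le t<N.
\end{equation}

\subsection{Bialgebra cohomology}

Let $B$ be a finite connected graded Hopf algebra in a semisimple braided
tensor category $\cD$. Let $T\in\cD$ be transparent, meaning that its double
braiding with every object is the identity. Put
$$
C^{p,q}(B,T)=\Hom_\cD(B^{\ot p},B^{\ot q}\ot T),\qquad p,q\ge0.
$$
Let $d_h:C^{p,q}\to C^{p+1,q}$ be the Hochschild differential for the diagonal
bimodule $B^{\ot q}$. Let $d_c:C^{p,q}\to C^{p,q+1}$ be the dual differential
for the codiagonal bicomodule $B^{\ot p}$. The factor $T$ is carried along by
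the braiding. This is the Gerstenhaber--Schack bicomplex \cite{gs,akm}, with
both edges included. We write $H^n(B,T)$ for the cohomology of
$d_h+(-1)^pd_c$, and $H^n(B)=H^n(B,\one)$. The normalized subcomplex
$\Hom(B_+^{\ot p},B_+^{\ot q}\ot T)$, where $B_+=\ker\eps$, has the same
cohomology.

Since $T$ is transparent, the trivial action and coaction make it a
Yetter--Drinfeld module. For ordinary Hopf algebras the following statement is
due to Taillefer \cite{t}.

\begin{proposition}\label{ext}
$H^n(B,T)\cong\Ext^n_{\YD(B)}(\one,T)$.
\end{proposition}

\begin{proof}
By \cite{bd}, $\YD(B)$ is equivalent to the category of Hopf bimodules over
$B$, with $\one$ and $T$ corresponding to $B$ and $B\ot T$. In that category
$B$ has the bar resolution $P_p=B\ot B^{\ot p}\ot B$, and $B\ot T$ has the
cobar resolution $I^q=B\ot(B^{\ot q}\ot T)\ot B$. The functor
$X\mapsto B\ot X\ot B$ from bicomodules to Hopf bimodules is left adjoint to
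the forgetful functor, and both are exact. Also $I^q$ is a cofree bicomodule.
Hence
$$
\Ext^r(P_p,I^q)=\Ext^r_\cD(B^{\ot p},B^{\ot q}\ot T),
$$
which is $C^{p,q}(B,T)$ for $r=0$ and zero for $r>0$. The two resolutions
induce $d_h$ and $d_c$. So the total complex computes $\Ext^*(B,B\ot T)$.
\end{proof}

\section{Quasi-bialgebras in the center}

Let $\cC$ have the Chevalley property, and let $\cD=\cZ(\cC_0)$. This is a
braided fusion category. A quasi-bialgebra $(A,m,u,\Delta,\eps,\Phi)$ in $\cD$
is defined by the axioms of \cite{d}. Here $A^{\ot n}$ is the braided tensor
product of algebras, and its ``elements'', such as $\Phi$ or a twist, are
morphisms $\one\to A^{\ot n}$. The $A$-modules in $\cC_0$ form a monoidal
category ${}_A\cC_0$, where the half-braiding of $A$ is used to act on a
tensor product. Twisting $A$ replaces ${}_A\cC_0$ by an equivalent monoidal
category.

Call $A$ \emph{local} if $I=\ker\eps$ is nilpotent. The counit axioms give
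$\Delta(I)\subset I\ot A+A\ot I$ and $\Phi-1\in I^{\ot3}$. So in that case
$\gr A=\bigoplus I^n/I^{n+1}$ is a finite pre-Nichols algebra of $I/I^2$.

\subsection{Reconstruction}

The next proposition is a form of braided reconstruction \cite{maj}. For Hopf
algebras, compare \cite{abm,aam}.

\begin{proposition}\label{rec}
There is a local quasi-bialgebra $A$ in $\cD$ such that $\cC\cong{}_A\cC_0$ as
monoidal categories and $I/I^2=V_\cC$.
\end{proposition}

\begin{proof}
Let $\cE$ be the category of objects of $\cC$ equipped with a half-braiding
with all objects of $\cC_0$. It is a finite tensor category containing $\cD$.
The forgetful functor $\cE\to\cC$ has the exact right adjoint
$R(X)=\bigoplus_SS\ot X\ot S^*$, summed over the simple objects, and
$R(\cC_0)\subset\cD$. Let $e:P\to\one$ be the projective cover of $\one$ in
$\cE$. Then $P$ is projective in $\cC$, and for $S\in\cC_0$
$$
\Hom_\cC(P,S)=\Hom_\cE(P,RS)=\Hom_\cD(\one,RS)=\Hom_\cC(\one,S).
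$$
So $P$ is also the projective cover of $\one$ in $\cC$. Its half-braiding
makes $V_\cC=\rad P/\rad^2P$ an object of $\cD$. Up to isomorphism, this
object depends only on $\cC$.

Let $F:\cC\to\cC_0$ be the right adjoint of $S\mapsto P\ot S$. It is exact and
faithful, and $e$ identifies $F|_{\cC_0}$ with the identity. The half-braiding
of $P$ makes both functors $\cC_0$-bimodule functors. So the associated monad
is $A\ot-$, where $A=F(P)$ is an algebra in $\cD$ with augmentation
$\eps=F(e)$. By the Barr--Beck theorem, $F$ identifies $\cC$ with ${}_A\cC_0$.
The semisimple modules are those killed by $I$. Hence $I$ is nilpotent and
$I/I^2=V_\cC$.

The map $(e\ot\id,\id\ot e)$ from $P\ot P$ to the fiber product
$P\times_\one P$ is onto. By projectivity there is $\delta:P\to P\ot P$ in
$\cE$ with $(e\ot\id)\delta=\id=(\id\ot e)\delta$. Let
$J_{X,Y}:FX\ot FY\to F(X\ot Y)$ be adjoint to the composition
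$$
P\ot FX\ot FY\xrightarrow{\ \delta\ }P\ot P\ot FX\ot FY\cong
P\ot FX\ot P\ot FY\to X\ot Y.
$$
Then $J_{\one,X}=J_{X,\one}=\id$. Since $\delta$ is a morphism in $\cE$, $J$
respects the action of $\cC_0$ on the left, in the middle and on the right. So
$J_{X,Y}$ is invertible for $X\in\cC_0$, and then for all $X$ by induction on
length.

For $Z\in\cD$, call a natural morphism
$$
\eta:Z\ot FX_1\ot\dots\ot FX_n\to FX_1\ot\dots\ot FX_n
$$
admissible if it respects the action of $\cC_0$ at both ends and between
neighboring arguments. At the left end, $Z$ is moved by its half-braiding. Any
$\varphi\in\Hom_\cD(Z,A^{\ot n})$ gives an admissible $\eta$: move the $i$-th
copy of $A$ to $FX_i$ and let it act.

This correspondence is bijective, with inverse
$\varphi=\eta_{P,\dots,P}(\id\ot u^{\ot n})$. Indeed, admissibility and
naturality for the half-braiding of $P$ show that $\varphi$ is a morphism in
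$\cD$. They also show that, for $X_i=P\ot S_i$, the restriction of $\eta$ to
the subobjects $u\ot S_i$ is the action of $\varphi$. Naturality for the
counits $P\ot FX_i\to X_i$ then gives the same for all $X_i$.

Transported by $J$, the action of $A$ on $F(X\ot Y)$ is admissible, and so
defines $\Delta:A\to A\ot A$. The two isomorphisms
$FX\ot FY\ot FW\to F(X\ot Y\ot W)$ built from $J$ differ by an admissible
automorphism, which defines $\Phi$. Under the bijection above, composition
corresponds to multiplication. Substituting a tensor product for an argument
corresponds to $\Delta$, and substituting $\one$ corresponds to $\eps$. So the
quasi-bialgebra axioms follow from the monoidal axioms of $\cC$, and $(F,J)$
is a monoidal equivalence onto ${}_A\cC_0$.
\end{proof}

\subsection{Deformations}

We now apply the degree by degree argument of \cite[Proposition 2.3]{eg} to
all the structure maps at once.

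\begin{proposition}\label{rigid}
Let $A$ be a local quasi-bialgebra in $\cD$, and let $B=\gr A$. If $H^3(B)=0$,
then $A$ is twist equivalent to $B$.
\end{proposition}

\begin{proof}
Split the filtration of $A$, so that $A=B$ as an object, with the same unit
and counit. Suppose that $(m,\Delta,\Phi)$ agrees with the structure
$(m_0,\Delta_0,1)$ of $B$ up to terms which raise degree by at least $d>0$.
The terms of degree $d$ are normalized cochains $m_d\in C^{2,1}$,
$\Delta_d\in C^{1,2}$ and $\Phi_d\in C^{0,3}$. In degree $d$, associativity,
multiplicativity of $\Delta$, quasi-coassociativity and the pentagon identity
read
$$
d_hm_d=0,\quad d_cm_d+d_h\Delta_d=0,\quad d_c\Delta_d+d_h\Phi_d=0,\quad
d_c\Phi_d=0.
$$
So $(m_d,\Delta_d,-\Phi_d)$ is a $3$-cocycle of degree $d$. The spaces
$C^{p,0}$ vanish in positive degrees. Hence there are normalized
$f\in C^{1,1}$ and $j\in C^{0,2}$ of degree $d$ with
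$$
(m_d,\Delta_d,-\Phi_d)=(d_hf,\ -d_cf+d_hj,\ d_cj).
$$
Transport the structure along $\id+f$, and twist it by $1+j$. This leaves
lower degrees unchanged, and adds $(-d_hf,\ d_cf-d_hj,\ d_cj)$ to
$(m_d,\Delta_d,\Phi_d)$. So the terms of degree $d$ disappear. Since $B$ is
finite, finitely many such steps produce $B$.
\end{proof}

\subsection{Deduction of Theorems \ref{main} and \ref{main2}}\label{deduce}

Take $A$ as in Proposition \ref{rec}, and put $V=V_\cC$. Since $\gr A$ maps
onto $\cB(V)$, the latter is finite.

Suppose that $V$ is of diagonal type. The algebra $\gr A$ lies in the
subcategory generated by $V$. Map it to a pointed braided fusion category, and
embed that category in its center. The image of $\gr A$ is a Nichols algebra
by Theorem \ref{hlyy}(ii). Tensor functors are exact and faithful, so
$\gr A=\cB(V)$. Theorem \ref{main1} and Proposition \ref{rigid} now give
Theorem \ref{main2}.

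Let $\cC$ be pointed, with $\cC_0=\Vect_G^\omega$. The support of $V$ is the
set of $g$ with $\Ext^1(\one,g)\ne0$. So (a) implies (c), and (b) implies (c)
by Theorem \ref{main3}. Under (c) the support generates an abelian subgroup
$N$. Restriction is a braided tensor functor from the objects supported in $N$
to $\cZ(\Vect_N^\omega)$. By Theorem \ref{hlyy}(i), $V$ is therefore of
diagonal type, and Theorem \ref{main2} gives $\cC\cong\cC(G,\omega,V)$. The
criterion for equivalence holds because $\cC_0$ and $V_\cC$ are invariants of
$\cC$, and for $\cC(G,\omega,V)$ they are $\Vect_G^\omega$ and $V$.

Finally, let $H$ be a basic quasi-Hopf algebra whose group is abelian or whose
dimension is odd. In the second case $|G|$ is odd, since it divides $\dim H$.
So $\Rep H\cong\cC(G,\omega,V)=\Rep H_0$, where $H_0$ is the radically graded
quasi-Hopf algebra obtained by bosonization. Finite dimensional quasi-Hopf
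algebras with equivalent tensor categories are twist equivalent
\cite[Section 6.1]{egno}. So $H$ is a twist of $H_0$. Then $\gr H$ is the
twist of $H_0$ by the degree zero part of the same twist, and so $H$ is twist
equivalent to $\gr H$. \qed

\section{Proof of Theorem \ref{main1}}

We first pass to a category of the form $\cD_\chi$.

\begin{lemma}\label{change}
Let $F:\cD\to\cD'$ be a braided tensor functor between semisimple braided
tensor categories, and let $B$ be a finite connected graded Hopf algebra in
$\cD$. The simple objects $T$ with $\Hom(FT,\one)\ne0$ are transparent, and
$$
H^n(FB)\cong\bigoplus_TH^n(B,T)\ot\Hom(FT,\one),
$$
where the sum is over these objects.
\end{lemma}

\begin{proof}
The map
$$
\bigoplus_T\Hom(X,Y\ot T)\ot\Hom(FT,\one)\to\Hom(FX,FY),\qquad
f\ot t\mapsto(\id\ot t)F(f),
$$
is bijective. Indeed, by rigidity one may take $Y=\one$, and then $X$ simple.
By naturality of the braiding in $\cD'$, this map kills
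$(c_{T,Y}c_{Y,T}-\id)\ot t$. So $T$ is transparent if $t\ne0$. For the same
reason the map commutes with $d_h$ and $d_c$.
\end{proof}

Since $T=\one$ occurs in the sum, we may assume that $V$ lies in a pointed
braided fusion category $\cP$. Write $V=V_1\oplus\dots\oplus V_\theta$ with
$V_i$ invertible, and pull back the quadratic form of $\cP$ to
$\Gamma=\Z^\theta$ along $\alpha_i\mapsto V_i$. The result is
$Q(\mu)=\chi(\mu,\mu)$ for some bicharacter $\chi$ with values in roots of
unity. Abelian $3$-cocycles are classified by their quadratic forms
\cite[Section 8.4]{egno}. So there is a braided tensor functor
$\cD_\chi\to\cP$ which sends the line $\C_{\alpha_i}$ to $V_i$. If it sends
$\C_\lambda$ to $\one$, then $\lambda$ lies in the subgroup
$$
\Lambda=\{\lambda\in\Gamma:\ Q(\lambda)=1,\ b(\lambda,\mu)=1
\text{ for all }\mu\in\Gamma\}.
$$
For a basis $\Pi$ of $\Gamma$, put
$B_\Pi=\cB(\bigoplus_{\alpha\in\Pi}\C_\alpha)$. By Lemma \ref{change}, it is
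enough to prove the following.

\begin{proposition}\label{vanish}
If $B_\Pi$ is finite and $\lambda\in\Lambda$, then $H^3(B_\Pi,\C_\lambda)=0$.
\end{proposition}

Let $S_p(\Pi)\subset\Gamma$ be the set of degrees of $\Tor_p^{B_\Pi}(\C,\C)$.
Thus $S_0(\Pi)=\{0\}$ and $S_1(\Pi)=\Pi$. Every element of $S_p(\Pi)$ is a sum
of at least $p$ elements of $\Pi$. Call $\lambda$ \emph{critical} for $\Pi$ if
$\lambda\in S_3(\Pi)$, or $\lambda+\alpha_j\in S_2(\Pi)$ for some $j$.

\begin{lemma}\label{supp}
If $H^3(B_\Pi,\C_\lambda)\ne0$, then $\lambda$ is critical for $\Pi$ or for
$-\Pi$.
\end{lemma}

\begin{proof}
Filter the normalized complex by the total degree of the arguments of a
cochain. The terms of $d_h$ and $d_c$ in which $B_+$ acts or coacts raise this
degree, and the other terms preserve it. So the associated graded complex
consists of the maps from the reduced bar complex of $B_\Pi$ to its reduced
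cobar complex tensored with $\C_\lambda$. The cobar complex is dual to the bar
complex of $B_\Pi^*=B_{-\Pi}$. By the K\"unneth formula,
$\lambda\in S_p(\Pi)+S_q(-\Pi)$ for some $p,q$ with $p+q=3$.
\end{proof}

\begin{lemma}\label{pos}
Let $B_\Pi$ be finite, and let $\lambda\in\Lambda$ be critical for $\Pi$. Then
the coordinates of $\lambda$ in the basis $\Pi$ are nonnegative, and at least
two of them are positive.
\end{lemma}

\begin{proof}
The sum of the coordinates is positive. Suppose that some coordinate is
negative. Then $\lambda=\mu-\alpha_j$ with $\mu\in S_2(\Pi)$, and the $j$-th
coordinate of $\lambda$ is $-1$. So $\Gamma=\Z\lambda\oplus\Gamma'$, where
$\Gamma'$ is spanned by the $\alpha_l$ with $l\ne j$. Let
$\pi:\Gamma\to\Gamma'$ be the projection, and put
$\chi'=\chi\circ(\pi\times\pi)$.

Since $\lambda\in\Lambda$, the bicharacters $\chi$ and $\chi'$ have the same
quadratic form. So their Nichols algebras differ by a $2$-cocycle twist, and
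have the same dimension and the same set $S_2(\Pi)$. Now $\chi'$ factors
through a finite quotient of $\Gamma'$, which realizes its Nichols algebra in
Yetter--Drinfeld modules over that quotient. As $\pi(\mu)=\pi(\alpha_j)$, a
minimal relation of degree $\mu$ and the generator $x_j$ span isomorphic
Yetter--Drinfeld modules. This contradicts Theorem \ref{akm}.

It remains to exclude $\lambda=a\alpha_i$ with $a\ge1$. Let $q=Q(\alpha_i)$
have order $N\ge2$. Then $q^{a^2}=Q(\lambda)=1$. For $\C[x]/(x^N)$, the spaces
$\Tor_2$ and $\Tor_3$ lie in degrees $N$ and $N+1$. So if
$\lambda\in S_3(\Pi)$ or $\lambda+\alpha_i\in S_2(\Pi)$, then $a=N\pm1$. This
gives $q^{a^2}=q\ne1$, which is false.

Hence $a\alpha_i+\alpha_j\in S_2(\Pi)$ for some $j\ne i$. By (\ref{basis}),
the relations in these degrees are generated by $x_i^N$ and
$(\ad x_i)^{m_{ij}+1}(x_j)$. The second follows from the first if
$m_{ij}+1=N$. Therefore $a=m_{ij}+1<N$, and (\ref{mij}) gives
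$b(\alpha_i,\alpha_j)=q^{1-a}$. But then
$$
1=b(\lambda,\alpha_j)=q^{a-a^2}=q^a,
$$
which is impossible for $0<a<N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vanish}]
Suppose that $H^3(B_\Pi,\C_\lambda)\ne0$. For degree reasons, a
one-dimensional Yetter--Drinfeld module has trivial action and coaction. So
the equivalence (\ref{ydeq}) preserves $\one$ and $\C_\lambda$. By Proposition
\ref{ext}, $H^3(B_{\Pi'},\C_\lambda)\ne0$ for every reflection $\Pi'$ of
$\Pi$.

By Lemmas \ref{supp} and \ref{pos}, in each such basis $\lambda$ has at least
two nonzero coordinates, and they all have the same sign. Passing from $\Pi'$
to $R_i\Pi'$ changes only the $i$-th coordinate of $\lambda$. So this sign is
the same for all reflections of $\Pi$. It is opposite for $\Pi$ and $-\Pi$,
and this contradicts Lemma \ref{weyl}(i).
\end{proof}

This completes the proof of Theorem \ref{main1}.

\section{Proof of Theorem \ref{main3}}

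We reduce modulo a prime and degenerate to diagonal type. This idea is due to
Heckenberger, Meir and Vendramin \cite{hmv}, and is also used in \cite{ahv}.
Here it has the further advantage of removing the cocycle $\omega$.

\begin{lemma}\label{odd}
Over a field of odd characteristic, consider a finite Nichols algebra of rank
two in $\cD_\chi$. Suppose that $q_1=Q(\alpha_1)$, $q_2=Q(\alpha_2)$ and
$r=b(\alpha_1,\alpha_2)$ have odd order, and that $r\ne1$. Then one of
$m_{12},m_{21}$ is $1$, and the other is at most $3$.
\end{lemma}

\begin{proof}
The hypotheses are preserved by reflections. By Lemma \ref{weyl}(ii), it is
enough to show that the condition $(m_{12},m_{21})=(1,m)$, with $m\le3$, is
preserved by $R_1$ and $R_2$.

Since $1+q_1\ne0$, formula (\ref{mij}) gives $q_1r=1$. Hence $R_1$ does not
change the triple $(q_1,r,q_2)$. The same holds for $R_2$ if $q_2^mr=1$.
Otherwise $1+q_2+\dots+q_2^m=0$, which forces $m=2$ and $q_2^3=1$. Then $R_2$
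produces the triple $(rq_2,(rq_2)^{-1},q_2)$. So again $m_{12}=1$, while
$m_{21}$ is unchanged.
\end{proof}

Suppose that Theorem \ref{main3} fails, and take a counterexample with $|G|$
minimal. Let $U\in\cZ(\Vect_G^\omega)$ have a finite Nichols algebra. The part
of $U$ supported in a subgroup $H$ is an object of $\cZ(\Vect_H^\omega)$ with
the same property. Hence
\begin{equation}\label{min}
\text{two noncommuting elements of the support of $U$ generate $G$.}
\end{equation}
Choose $\omega$ with values in the $|G|$-th roots of unity. If $U$ is simple,
an element $g$ of its support acts on $U_g$ by a scalar $q$. Since $q^{|g|}$
is a product of values of $\omega^{\pm1}$, the order of $q$ is odd.

\begin{lemma}\label{simple}
Some simple object of $\cZ(\Vect_G^\omega)$ has a finite Nichols algebra and a
noncommutative support.
\end{lemma}

\begin{proof}
Suppose not. By (\ref{min}), there is a pair $M=(M_1,M_2)$ of simple objects
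whose supports together generate $G$, with $\cB(M)$ finite. Supports of simple
objects are conjugacy classes, so every reflection of $M$ has the same
properties. Each of the two supports is commutative, and $G$ is not. So in
every reflection there are nonzero $x\in(M_1)_g$ and $y\in(M_2)_h$ with
$gh\ne hg$. As $g$ has odd order, $g^2$ does not commute with $h$ either.

In the tensor algebra, $(\ad x)^2(y)$ is a linear combination of $xxy$, $xy'x$
and $y''xx$, in which $xxy$ has coefficient $1$. Here $y'$ and $y''$ have
degrees $ghg^{-1}$ and $g^2hg^{-2}$. Apply the quantum symmetrizer, and take
the component in $M_1\ot M_1\ot(M_2)_h$. Moving a factor to the right by the
braiding does not change its degree. So only $xxy$ contributes, and the result
is $(1+q)\,x\ot x\ot y\ne0$.

Thus $m_{12}\ge2$, and likewise $m_{21}\ge2$, in every reflection. This
contradicts Lemma \ref{weyl}(ii).
\end{proof}

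Let $V$ be as in Lemma \ref{simple}, with support $X$. By (\ref{min}), $G$ is
generated by two conjugate elements $g,h\in X$. So $G/G'$ is cyclic, generated
by $g$, and hence $G'=[G,G']\ne1$.

\begin{lemma}
$G'$ is a $p$-group for some prime $p$.
\end{lemma}

\begin{proof}
By the Feit--Thompson theorem, $G$ is solvable. Let $G'/L$ be a chief factor
of $G$; it is a $p$-group. The subgroup $L\langle g\rangle$ is proper. So by
(\ref{min}), $g$ commutes with its $L$-conjugates, and the same holds for $h$.
Therefore $s=g-1$ and $t=h-1$ have square zero on every chief factor $E$ of
$G$ inside $L$.

Extend the scalars of $E$ to an algebraic closure. In any composition factor,
take an eigenvector $v\in\ker s$ of $st$. The span of $v$ and $tv$ is a
submodule, so the factor has dimension at most $2$. By the Fong--Swan theorem
this dimension divides $|G|$, so it is $1$. Thus $G$ acts on $E$ unipotently,
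and hence trivially.

So $L$ lies in the hypercenter of $G$, and $G'$ is nilpotent. A Sylow subgroup
$S$ of $G'$ for a prime other than $p$ lies in $L$. It also satisfies
$[G,S]=S$, since $[G,G']=G'$. Hence $S=1$.
\end{proof}

Let $k=\overline{\mathbb F}_p$. The twisted Yetter--Drinfeld module $V$ is
defined over a number field, and has a graded invariant lattice at a prime
above $p$. Reduce it to $k$. The quantum symmetrizers of large degree remain
zero, so the Nichols algebra remains finite. The scalar $q$ reduces to an
element $\bar q\in k^\times$ of odd order.

Since $G'$ is a $p$-group, the reduction of $\omega$ is cohomologous to a
cocycle inflated from the cyclic group $G/G'$. It therefore becomes trivial on
$$
\tilde G=G\times_{G/G'}\Z=G'\rtimes\langle\tilde g\rangle,\qquad
\tilde g=(g,1).
$$
Lift the grading by $x\mapsto(x,1)$, $x\in X$, and twist by a trivializing
$2$-cochain. We obtain an ordinary Yetter--Drinfeld module $W$ over $k\tilde G$
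with isomorphic braid group representations. So $\cB(W)$ is finite, $W$ is
supported on the class of $\tilde g$, and $\tilde g$ acts on $W_{\tilde g}$ by
$\bar q$. Some positive power of $\tilde g$ is central and acts trivially on
$W$. Dividing by it, we may assume that $\tilde G$ is finite.

Let $H=\cB(W)\#k\tilde G$, and let $J$ be the Hopf ideal generated by the
elements $x-1$, $x\in G'$. Then $\bar H=\bigoplus J^n/J^{n+1}$ is a finite
dimensional Hopf algebra, graded by $n$ and by the degree in $\cB(W)$. We
describe two of its components.

In bidegree $(0,1)$ it is $W_{G'}\ot k\langle\tilde g\rangle$. The space of
coinvariants $W_{G'}$ is nonzero, because $G'$ is a $p$-group. It is spanned
by the image of $W_{\tilde g}$, because $G'$ is transitive on the support. So
this component contains an element $v\ne0$ with
$$
\Delta(v)=v\ot1+\tilde g\ot v,\qquad \tilde gv\tilde g^{-1}=\bar qv.
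$$

In bidegree $(1,0)$ it is ${\mathfrak a}\ot k\langle\tilde g\rangle$, where
${\mathfrak a}=(G'/[G',G'])\ot_\Z k\ne0$ consists of primitive elements. The
eigenvalues of $\tilde g$ on ${\mathfrak a}$ have odd order. They differ from
$1$, since $G'=[G,G']$. They are permuted by $\xi\mapsto\xi^p$, since the
action is defined over $\mathbb F_p$.

Let $a\in{\mathfrak a}$ be an eigenvector with eigenvalue $\xi$. The graded
Hopf subalgebra of $\bar H$ generated by $\tilde g$, $a$ and $v$ maps onto
$\cB(ka\oplus kv)\#k\langle\tilde g\rangle$. So the Nichols algebra with
$(q_1,r,q_2)=(1,\xi,\bar q)$ is finite. By (\ref{mij}), $m_{12}=p-1\ge2$.
Lemma \ref{odd} then gives $p=3$ and $m_{21}=1$, that is, $\bar q\xi=1$.

The same argument applies to the eigenvalue $\xi^3$. Hence $\xi^2=1$, although
$\xi\ne1$ has odd order. This contradiction proves Theorem \ref{main3}. \qed

\end{document}
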